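\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[cm]{fullpage}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}[Proposition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\jq}{\langle q\rangle}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\la}{\lessapprox}

\begin{document}

\title{Global smooth solutions of the compressible Navier-Stokes equations through shock formation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study sound waves of amplitude $\e$ in a three-dimensional barotropic gas with small viscosity $\nu$. For smooth, compactly supported, irrotational data the inviscid flow steepens into a shock at a time of about $e^{\tau_*/\e}$, where $\tau_*$ is an explicit constant. We prove that the viscous flow is globally smooth whenever $\e\log(1/\nu)\le(1+\gamma)\tau_*$, where $\gamma>0$ is an absolute constant. No symmetry is assumed. The admissible amplitude is thus only logarithmically small in the viscosity, and the range includes flows in which shocks form long before linear damping sets in. We then show that as $\nu\to0$ the wave follows an entropy solution of Burgers' equation, shocks included, until it is absorbed. The proof splits the velocity into irrotational and incompressible parts and compares the former with a modified system having artificial viscosity.
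\end{abstract}

\maketitle

\section{Introduction}

A viscous barotropic gas filling $\R^3$ obeys the compressible Navier-Stokes equations
\begin{equation}\label{NS}
\begin{split}
\partial_t\rho+\nabla\cdot(\rho u)&=0,\\
\rho(\partial_tu+u\cdot\nabla u)+\nabla P(\rho)&=\nu\cA u,\qquad \cA u=2\nabla(\nabla\cdot u)-\mu\,\nabla\times\nabla\times u .
\end{split}
\end{equation}
Here $\rho$ is the density, $u$ is the velocity, and the pressure $P$ is smooth with $P'(1)=1$. The number $\nu$ is the diffusivity of sound, and $\mu\nu$ is the shear viscosity, with $\mu>0$ fixed. We assume genuine nonlinearity, that is, $a:=1+\frac12P''(1)\ne0$. We write $\vr=\rho-1$ and $U=(\vr,u)$. Two questions motivate this paper. How large can a sound wave be, as $\nu\to0$, and still produce a global smooth flow? Can that flow be followed through the formation of shocks?

Global smooth solutions near rest were constructed by Matsumura and Nishida \cite{MN} and Kawashima \cite{Ka}, and in critical spaces by Danchin \cite{Da}. For data of fixed shape and amplitude $\e$, the energy method requires $\e\lesssim\nu$, and the improvements known to us still bound $\e$ by a positive power of $\nu$. The same is true of the global theorem of Jonov and Sideris \cite{JS} for a scalar dissipative wave equation with a fixed nonlinearity violating the null condition. Rousset and Sun \cite{RS} obtain bounds uniform in $\nu$ for the Navier-Stokes-Poisson system, whose small inviscid irrotational solutions are global.

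For $\nu=0$, on the other hand, small solutions break down, as Sideris \cite{Si} showed. John \cite{Jo} and H\"ormander \cite{Ho} found that the lifespan of small irrotational waves is at least $e^{(\tau_*-o(1))/\e}$, and Christodoulou and Miao \cite{CM} describe the shock that ends it. Ginsberg and Rodnianski \cite{GR} study the later decay of irrotational shocks. Linear damping acts at time $1/\nu$, so shocks come first exactly when $\e\log(1/\nu)>\tau_*$. In nonlinear acoustics this regime is modeled by a Burgers equation for spherical waves; see Lighthill \cite{Li} and Crighton and Scott \cite{CS}.

The rigorous theory of viscous shock formation is one-dimensional \cite{BB,CP,CG,ACG}. In several dimensions Gu\`es, M\'etivier, Williams and Zumbrun \cite{GMWZ}, following Goodman and Xin \cite{GX}, justify the viscous regularization of a shock that is already present, locally in time. We know of no earlier construction, without symmetry, of smooth solutions of \eqref{NS} that pass through shock formation in the limit $\nu\to0$.

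Our starting point is the work of Goh, Wayne and Welter \cite{GWW}, which builds on Hoff and Zumbrun \cite{HZ}. They study a modified system with artificial viscosity and recover the momentum from its divergence and curl. The irrotational part then evolves by a composition of the heat and wave evolutions, the incompressible part evolves by the heat equation, and both are followed in weighted spaces. Their aim is the long-time expansion of small solutions at fixed viscosity. We use the same splitting and the same kind of modified system to keep the shock apart from the vorticity. The irrotational part of the flow has size $\e$ and forms shocks, while the incompressible part stays of size $\nu$.

To state the result, write $x=r\theta$ with $|\theta|=1$, and $q=r-t$. Fix $\vr_0,\phi_0\in C_c^\infty(\R^3)$, not both zero, and set
\begin{equation}\label{rad}
\Phi_0(q,\theta)=-\frac1{4\pi}\Big(\int_{y\cdot\theta=q}\vr_0\,dS+\partial_q\int_{y\cdot\theta=q}\phi_0\,dS\Big),\qquad
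\frac1{\tau_*}=\max_{q,\theta}\big(-a\,\partial_q^2\Phi_0\big)>0 .
\end{equation}
For each $\theta$ let $\cV(\tau,q,\theta)$ be the entropy solution of
\begin{equation}\label{Burgers}
\partial_\tau\cV+a\cV\partial_q\cV=0,\qquad \cV|_{\tau=0}=\partial_q\Phi_0 .
\end{equation}
It is smooth for $\tau<\tau_*$. For each $\tau>\tau_*$ it has shocks for an open set of directions $\theta$. We fix $s=1000$, making no attempt to economize on derivatives.

\begin{Theorem}\label{t:Summary}
There is an absolute constant $\gamma\in(0,1)$ with the following property. Given $P,\mu,\vr_0,\phi_0$ as above, there exist $\delta,\nu_0>0$ such that if
\begin{equation}\label{hyp}
0<\nu\le\nu_0,\qquad 0<\e\log(1/\nu)\le(1+\gamma)\tau_*,\qquad \|U_1\|_{H^s}\le\delta,
\end{equation}
then \eqref{NS} with $U(0)=\e(\vr_0,\nabla\phi_0)+\nu U_1$ has a unique global solution $U\in C([0,\infty);H^s)$, and $\inf\rho>0$. Furthermore, let $\nu\to0$ under \eqref{hyp}, with $\e\log(1/\nu)\to L>0$. Then for fixed $\tau>0$ and $t=e^{\tau/\e}$,
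\begin{equation}\label{limit}
\begin{aligned}
\big\|\e^{-1}U(t)-r^{-1}\cV(\tau,r-t,\theta)\,(1,\theta)\big\|_{L^2(\R^3)}&\to0&&\text{if }\tau<L,\\
\big\|\e^{-1}U(t)\big\|_{L^2(\R^3)}&\to0&&\text{if }\tau>L .
\end{aligned}
\end{equation}
\end{Theorem}

When $L>\tau_*$, the limit in \eqref{limit} is discontinuous for $\tau_*<\tau<L$. The shocks then form at time $\nu^{-\tau_*/L+o(1)}$, a power of $\nu$ earlier than the damping time. Our $\gamma$ is small and not optimized. The inviscid limit past shock formation at fixed $\e$ is not treated here.

The main obstacle is that $\int\|\nabla u\|_{L^\infty}dt$ is a negative power of $\nu$ in the shock layer, so that the usual energy estimate loses an exponentially large factor. Proposition \ref{p:Stab} reduces this loss to $\nu^{-\gamma}$. Its proof uses antiderivatives and a one-sided Lipschitz bound, an idea familiar in one dimension from Goodman \cite{Go} and Tadmor \cite{Ta}, together with the ghost weight of Alinhac \cite{Al}. The early stage of the flow is handled by the method of \cite{Jo,Ho}, and comparison with a viscous irrotational flow was also used in \cite{RS}.

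Section 2 collects linear estimates and introduces outgoing wave profiles. In section 3 we solve the equations up to a time before the first shock. In section 4 we build a viscous profile, prove that it is stable, and obtain global existence. Section 5 proves \eqref{limit}.

\subsection{Curl-divergence formulation}

Let $h(1)=0$ and $h'(\rho)=P'(\rho)/\rho$, so that $h'(1)=1$ and $h''(1)=2a-3$. Define
\[
\cD U=(\nabla\cdot u,\nabla\vr),\qquad
\nabla\cdot\mathsf f(U)=\Big(\nabla\cdot(\vr u),\ \nabla\big(\tfrac12|u|^2+h(1+\vr)-\vr\big)\Big),
\]
\[
\cN_\sigma(U)=\partial_tU+\cD U+\nabla\cdot\mathsf f(U)-\sigma\Delta U .
\]
Our modified system is $\cN_\nu(U)=0$, with $u$ a gradient. Its linear part is the heat-wave system of \cite{HZ,GWW}.

Let $\QQ=\nabla\Delta^{-1}\nabla\cdot$ and $\PP=1-\QQ$. For a solution of \eqref{NS} put
\[
\ell=\log\rho,\qquad \omega=\nabla\times u,\qquad v=\PP u,\qquad w=\QQ u+\nu\nabla\ell,\qquad \tilde U=(\vr,w).
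\]
The correction $\nu\nabla\ell$ is that of Bresch and Desjardins \cite{BD}. Using $\partial_t\ell=-\nabla\cdot u-u\cdot\nabla\ell$ and $u\cdot\nabla u=\frac12\nabla|u|^2+\omega\times u$, we find that \eqref{NS} is equivalent to
\begin{align}
\partial_tv-\mu\nu\Delta v&=\PP G,\qquad\qquad G=-\omega\times u+\nu(\rho^{-1}-1)\cA u,\label{veq}\\
\cN_\nu(\tilde U)&=\Big(-\nabla\cdot(\vr v),\ \QQ G-\nabla\big(w\cdot v+\tfrac12|v|^2\big)+\nu^2\nabla\big(\tfrac12|\nabla\ell|^2-\Delta\ell\big)\Big).\label{weq}
\end{align}
We use the standard local theory \cite{MN,Ka}: there is a unique local $H^s$ solution, and it continues as long as its $H^s$ norm is bounded and $\vr$ is uniformly small. We also use the Gagliardo-Nirenberg and Moser inequalities \cite{Ma}.

From now on \eqref{hyp} holds and $\nu$ is small. We set
\[
t_1=\nu^{\gamma-1},\qquad \e_*=1/\log(1/\nu),\qquad\text{so that}\quad \e\log t_1\le(1-\gamma^2)\tau_*,\quad \nu t_1=\nu^\gamma,\quad \e\le2\tau_*\e_* .
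\]
Constants $c,C>0$ may depend on $P,\mu,\vr_0,\phi_0,\gamma$, but not on $\nu,\e,U_1$ or time. We write $A\la B$ if $A\le C\nu^{-m\gamma}B$ for an \emph{absolute} constant $m$. Only finitely many such $m$ occur, and $\gamma$ is chosen so that $m\gamma\le10^{-3}$ for all of them.

The $L^2(\R^3)$ norm is $\|\cdot\|$, and $\jq=(1+q^2)^{1/2}$. Space-time norms are taken over an interval $[t_1,T]$, and we use
\begin{align*}
\|f\|_{\cX_j}&=\|f\|_{L^\infty H^j}+\nu^{1/2}\|\nabla f\|_{L^2H^j},\\
\|F\|_{\cF_j}&=\inf\big\{\|F_1\|_{L^1H^j}+\|F_2\|_{L^2H^j}:\ F=F_1+\nu^{1/2}\nabla\cdot F_2\big\}.
\end{align*}
The letter $\Omega$ stands for the rotations $x_i\partial_j-x_j\partial_i$, acting on vector fields as Lie derivatives, and $S=t\partial_t+x\cdot\nabla$. We write $\Gamma$ for any of $\partial_j,\Omega,S$, and $\Gamma^{\le k}Z$ for the collection of all $\Gamma^\alpha Z$ with $|\alpha|\le k$. These operators map gradients to gradients. Finally $\chi$ is a smooth function with $0\le\chi\le1$, equal to $1$ on $[-\frac14,\frac14]$ and supported in $[-\frac12,\frac12]$.

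\section{Preliminary analysis}

The three linear estimates below are proved in Appendix \ref{app:Lin}. A pair $Z=(z,w)$ is called irrotational if $w$ is a gradient.

\subsection{Weighted acoustic estimate}

The first estimate is of the type introduced by Klainerman and Sideris \cite{KS}.

\begin{Proposition}\label{p:Weight}
Let $Z=(z,w)$ be irrotational and let $F=\partial_tZ+\cD Z$. Then for $t\ge0$,

\textbf{(a)} $\|\jq\nabla Z\|+t\|\nabla\cdot w-\partial_rz\|\le C\big(\|\Gamma^{\le1}Z\|+t\|F\|\big)$,

\textbf{(b)} $\jt\|Z\|_{L^\infty}\le C\big(\|\Gamma^{\le3}Z\|+t\|F\|_{H^1}\big)$.
\end{Proposition}

\subsection{Heat evolution estimate}

A diffusing quantity spends little time near the sound cone.

\begin{Proposition}\label{p:Heat}
If $\partial_tz-\mu\nu\Delta z=F$, then $\|z\|_{\cX_0}+\|\jq^{-1}z\|_{L^2L^2}\le C\big(\|z(t_1)\|+\|F\|_{\cF_0}\big)$.
\end{Proposition}

\subsection{Heat-wave evolution estimate}

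A wave of frequency $\lambda$ disperses during its diffusive lifetime $(\nu\lambda^2)^{-1}$. This gains almost a factor $\nu^{1/2}$ over the bound supplied by dissipation alone.

\begin{Proposition}\label{p:HeatWave}
If $Z$ is irrotational and $\partial_tZ+\cD Z=F$, then
$\|Z\|_{L^2L^\infty}\le C|\log\nu|^{1/2}\big(\|Z\|_{\cX_2}+\|F\|_{\cF_2}\big)$.
\end{Proposition}

\subsection{Outgoing profiles}

To a function $\Psi(t,q,\theta)$ supported in $|q|\le t/2$ we associate the irrotational pair
\[
U[\Psi]=\Big(\frac{\Psi_q}{r}+b\,\frac{\Psi_q^2}{r^2},\ \nabla\frac{\Psi}{r}\Big),\qquad b=1-\frac a2 .
\]
Subscripts denote derivatives in the variables $(t,q,\theta)$. On such functions $\nabla=\theta\partial_q+r^{-1}\nabla_\theta$ and $S=t\partial_t+q\partial_q$. Also $r\sim t$ on their support, and $\|\Psi/r\|=\|\Psi\|_{L^2(dq\,d\theta)}$. The next identity is verified in Appendix \ref{app:Prof}.

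\begin{Proposition}\label{p:Profile}
Let $t\ge1$, $\sigma\in\{0,\nu\}$, $|U[\Psi]|\le\frac12$ and $e=\Psi_t+\frac a{2t}\Psi_q^2-\sigma\Psi_{qq}$. Then
\[
\cN_\sigma(U[\Psi])=\Big(\frac{e_q}{r}+\frac{2b\,(\Psi_qe_q-\sigma\Psi_{qq}^2)}{r^2},\ \nabla\frac er\Big)+\frac{\mathcal B}{r^3}.
\]
Here $\mathcal B$ is a finite sum of terms. Each is a smooth function of $(\theta,t/r,1/r,\Psi_q/r,\sigma)$ times one or more factors $\partial_q^j\Omega^k\Psi$ or $\partial_q^j\Omega^k(q\Psi_q)$ with $j+k\le3$.
\end{Proposition}

\section{Existence of solutions before shocks form}

Let $\phi_L$ solve the wave equation with data $(\phi_0,-\vr_0)$, supported in $|x|\le R$, and let $U_L=(-\partial_t\phi_L,\nabla\phi_L)$. Then $\phi_L$ is supported in $|q|\le R$. For large $r$, the function $r\phi_L$ is a smooth function of $(q,\theta,1/r)$ which equals $\Phi_0$ at $1/r=0$; see \cite[Section 6.2]{Ho}.

Let $\Xi(\tau,q,\theta)$ solve $\Xi_\tau+\frac a2\Xi_q^2=0$ with $\Xi|_{\tau=0}=\Phi_0$. For $\tau<\tau_*$ it is smooth and supported in $|q|\le R$, and $\Xi_q=\cV$. On $[0,t_1]$ we define
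\[
\Phi^\circ=\e\,\Xi(\e\log t,q,\theta),\qquad U^\circ=\chi(\e t)\,\e U_L+(1-\chi(\e t))\,U[\Phi^\circ].
\]
Put $N=s+20$ and $\eta=\e\log^2\e+\nu^\gamma$. Note that $\eta\to0$ as $\nu\to0$.

Since $\e\log t_1$ stays away from $\tau_*$, we have $\|\Gamma^\alpha U^\circ\|+\jt\|\Gamma^\alpha U^\circ\|_{L^\infty}\le C_\alpha\e$. For $t\ge1/(2\e)$, Proposition \ref{p:Profile} with $\sigma=e=0$ gives $\|\Gamma^{\le N}\cN_0(U^\circ)\|\le C\e t^{-2}$. For $t\le1/(2\e)$ the quadratic terms are $O(\e^2/\jt)$ in the same norm. Where $\chi'(\e t)\neq0$ we have $\|\Gamma^{\le N}(\e U_L-U[\Phi^\circ])\|\le C\e^2|\log\e|$. Hence $\|\Gamma^{\le N}\cN_0(U^\circ)\|\le C\e^2|\log\e|/\jt$ for $t\le1/(2\e)$. The viscous term contributes $O(\nu\e)$. The residual $\mathcal R=\cN_\nu(U^\circ)$ therefore satisfies
\begin{equation}\label{res0}
\int_0^{t_1}\|\Gamma^{\le N}\mathcal R\|\,dt+\sup_{t\le t_1}\jt\|\Gamma^{\le N}\mathcal R\|\le C\e\eta .
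\end{equation}

\begin{Proposition}\label{p:Early}
The solution $\bar U=(\bar\vr,\bar u)$, $\bar u=\nabla\bar\phi$, of $\cN_\nu(\bar U)=0$ with data $\e(\vr_0,\nabla\phi_0)$ exists on $[0,t_1]$. On this interval,

\textbf{(a)} $\|\Gamma^{\le N}(\bar U-U^\circ)\|+\jt\|\Gamma^{\le N-3}(\bar U-U^\circ)\|_{L^\infty}\le C\e\eta$,

\textbf{(b)} $\|\Gamma^{\le N}\bar\phi\|+\|\jq\nabla\Gamma^{\le N-3}\bar\phi\|+\|\jq\bar\vr\|+t\|\bar\vr-\partial_r\bar\phi\|\le C\e$.
\end{Proposition}

\begin{proof}
The system is semilinear parabolic, so its solution exists, and is of Schwartz class in $x$, as long as it is uniformly small. The potential is defined by
\[
\partial_t\bar\phi+h(\bar\rho)+\tfrac12|\bar u|^2=\nu\Delta\bar\phi,\qquad \bar\phi(0)=\e\phi_0,\qquad \bar\rho=1+\bar\vr .
\]
Let $E=\|\Gamma^{\le N}(\bar U-U^\circ)\|$ and $X=\jt\|\Gamma^{\le N-3}(\bar U-U^\circ)\|_{L^\infty}$. Both vanish at $t=0$. We argue by continuity, assuming $E+X\le\e$.

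Translations and rotations commute with the system, and
\[
(S+1)(\partial_t+\cD-\nu\Delta)=(\partial_t+\cD-\nu\Delta)S+\nu\Delta .
\]
Thus for $|\alpha|\le N$ the irrotational pair $(z,w)=\Gamma^\alpha(\bar U-U^\circ)$ satisfies
\begin{equation}\label{comm}
\begin{split}
\partial_tz+\bar u\cdot\nabla z+\bar\rho\,\nabla\cdot w-\nu\Delta z&=F^0,\\
\partial_tw+\bar u\cdot\nabla w+h'(\bar\rho)\nabla z-\nu\Delta w&=F'.
\end{split}
\end{equation}
The right side consists of terms $\Gamma^{\le N}\mathcal R$, terms $\nu\Delta\Gamma^\beta(\bar U-U^\circ)$ with $|\beta|<|\alpha|$, and products. Each product has at least two factors, and at least one of them comes from $\bar U-U^\circ$. No such factor has order above $N$, and at most one has order above $N-3$. The products are therefore bounded in $L^2$ by $C\e E/\jt$.

Multiply \eqref{comm} by $(h'(\bar\rho)z,\bar\rho w)$ and integrate. First derivatives of the coefficients are $O(\e/\jt)$. The viscous commutators are absorbed by the dissipation, at the cost of a term $C\nu E^2$. For an energy $\tilde E\sim E$ we obtain
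\[
\frac{d}{dt}\tilde E^2\le C\Big(\frac{\e}{\jt}+\nu\Big)\tilde E^2+C\|\Gamma^{\le N}\mathcal R\|\,\tilde E .
\]
Since $\e\log t_1\le\tau_*$ and $\nu t_1\le1$, \eqref{res0} gives $E\le C\e\eta$. For $|\alpha|\le N-3$, equation \eqref{comm} also gives
\[
t\|(\partial_t+\cD)(z,w)\|_{H^1}\le C(\e+\nu t)E+Ct\|\Gamma^{\le N}\mathcal R\|\le C\e\eta .
\]
Proposition \ref{p:Weight}\textbf{(b)} then yields $X\le C\e\eta$. This closes the argument and proves \textbf{(a)}.

For \textbf{(b)}, let $Y=(\bar\phi,\nabla\Delta^{-1}\bar\vr)$. This pair is irrotational, $\cD Y=\bar U$, and
\[
(\partial_t+\cD-\nu\Delta)Y=-\Big(\tfrac12|\bar u|^2+h(\bar\rho)-\bar\vr,\ \QQ(\bar\vr\bar u)\Big).
\]
The projection $\QQ$ commutes with $\Gamma$. By \textbf{(a)}, $\Gamma^{\le N}$ of the right side is $O(\e^2/\jt)$ in $L^2$. The field $\nabla\Delta^{-1}\vr_0$ is a symbol of order $-2$, so $\|\Gamma^{\le N}Y(0)\|\le C\e$. The energy estimate gives $\|\Gamma^{\le N}Y\|\le C\e+C\e^2\log t_1\le C\e$. It follows that $t\|(\partial_t+\cD)\Gamma^{\le N-3}Y\|\le C\e$, and Proposition \ref{p:Weight}\textbf{(a)} finishes the proof.
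\end{proof}

\begin{Corollary}\label{c:Early}
Let $\bar\ell=\log\bar\rho$ and $U^\sharp=(\bar\vr,\bar u-\nu\nabla\bar\ell)$. If $\delta$ is small, the solution of \eqref{NS} exists on $[0,t_1]$, and there $\|U-U^\sharp\|_{H^s}\le C(\e+\delta)\nu$.
\end{Corollary}

\begin{proof}
We read the computation leading to \eqref{weq} backwards. The pair $U^\sharp=(\bar\vr,u^\sharp)$ satisfies the continuity equation exactly. It satisfies the momentum equation, divided by $\bar\rho$, with error
\[
-\nu(\bar\rho^{-1}-1)\cA u^\sharp-\nu^2\nabla\big(\tfrac12|\nabla\bar\ell|^2-\Delta\bar\ell\big).
\]
By Proposition \ref{p:Early}, this error is $O(\nu\e^2/\jt+\nu^2\e)$ in $H^s$, and $\|U^\sharp\|_{W^{s+2,\infty}}\le C\e/\jt$.

Assume $\|U-U^\sharp\|_{H^s}\le\nu$, and subtract the two systems. We perform the $H^s$ energy estimate with weights $h'(\rho)$ and $\rho$, absorbing the viscous commutators as before. For an energy $\tilde E\sim\|U-U^\sharp\|_{H^s}$ this gives
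\[
\frac d{dt}\tilde E^2\le C\Big(\frac\e\jt+\nu\Big)\tilde E^2+C\Big(\frac{\nu\e^2}{\jt}+\nu^2\e\Big)\tilde E,\qquad \tilde E(0)\le C(\e+\delta)\nu .
\]
Gronwall's inequality proves the stated bound, which improves the assumption.
\end{proof}

\section{Existence of solutions through shock formation}

\subsection{The viscous profile}

The error $\e\eta$ in Proposition \ref{p:Early} is too large to survive the shock stage. We therefore restart the profile at time $t_1$ from $\bar U$ itself. For each $\theta$, let $\Phi$ solve
\begin{equation}\label{HJ}
\Phi_t+\frac a{2t}\Phi_q^2=\nu\Phi_{qq}\quad(t\ge t_1,\ q\in\R),\qquad \Phi|_{t=t_1}=\chi(q/t_1)\,r\bar\phi(t_1,r\theta).
\end{equation}
Then $V=\Phi_q$ solves the viscous Burgers equation $V_t+\frac atVV_q=\nu V_{qq}$. We set
\[
\Psi=\chi(q/t)\Phi,\qquad U^*=(\vr^*,u^*)=U[\Psi],\qquad \rho^*=1+\vr^*,\qquad p=\Psi_{qq}/r .
\]
The following bounds are proved in Appendix \ref{app:Visc}.

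\begin{Proposition}\label{p:Visc}
For $t\ge t_1$, and uniformly in $T$, the following hold.

\textbf{(a)} $|V|\le C\e$, $aV_q\le C\e$, and $\sup_\theta\big(\|V\|_{L^\infty_tL^2_q}+\nu^{1/2}\|V\|_{L^2_tL^2_q}\big)\le C\e$.

\textbf{(b)} $|U^*|\le C\e_*/t$, $\ \jq|\nabla^jU^*|\la1/t$ for $j\le s$, $\ \|U^*\|_{\cX_s}\la1$, and $\|U^*-r^{-1}\chi(q/t)V(1,\theta)\|\la1/t$.

\textbf{(c)} For $t\le1/\nu$ we have $ap\le C\e_*/t$, $\ \jq|p|\la1/t$, and
\[
|\partial_t\vr^*+p|+|\nabla\vr^*-p\,\theta|+|\nabla u^*-p\,\theta\otimes\theta|\la t^{-2}.
\]

\textbf{(d)} $\|U^*(t_1)-\bar U(t_1)\|+\|\cN_\nu(U^*)\|_{L^1H^2}\la\nu$.

\textbf{(e)} $\big\|\PP\big[(1/\rho^*-1)\cA u^*\big]\big\|\la t^{-3/2}$.
\end{Proposition}

\subsection{Linear stability of the shock layer}

Let $\mathcal L$ be the linearization of $\cN_\nu$ at $U^*$:
\[
\mathcal LW=\partial_tW+\cD W+\nabla\cdot\big(\mathsf f'(U^*)W\big)-\nu\Delta W .
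\]

\begin{Proposition}\label{p:Stab}
If $\mathcal LW=F$, then $\|W\|_{\cX_0}\le C\nu^{-\gamma}\big(\|W(t_1)\|+\|F\|_{\cF_0}\big)$.
\end{Proposition}

\begin{proof}
Write $F=F_1+\nu^{1/2}\nabla\cdot F_2$. Since $|U^*|\le C/t$, the direct energy estimate is
\begin{equation}\label{direct}
\frac d{dt}\|W\|^2+\nu\|\nabla W\|^2\le\frac{C}{\nu t^2}\|W\|^2+2\|F_1\|\|W\|+C\|F_2\|^2 .
\end{equation}
On $[1/\nu,\infty)$ the coefficient $1/(\nu t^2)$ has integral one. So we may assume $T\le1/\nu$. Then $1/(\nu t^2)\le\nu^{1-2\gamma}$, and by \eqref{direct} it suffices to show
\begin{equation}\label{goal}
\nu^{1/2}\|W\|_{L^2L^2}\le C\big(\|W(t_1)\|+\|F\|_{\cF_0}\big).
\end{equation}

Let $W^0=(z^0,w^0)$ solve $(\partial_t+\cD-\nu\Delta)W^0=F$ with $W^0(t_1)=W(t_1)$. Its $\cX_0$ norm is bounded by the right side of \eqref{goal}. For the rest of the proof we drop the stars and put $k=h'(\rho)$. Let $Y=(\varphi,\zeta)$ solve, with zero data,
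\begin{equation}\label{anti}
\begin{split}
\partial_t\varphi+u\cdot\nabla\varphi+k\,\nabla\cdot\zeta-\nu\Delta\varphi&=-u\cdot w^0-(k-1)z^0,\\
\partial_t\zeta+u\cdot\nabla\zeta+\rho\nabla\varphi+\zeta\,\nabla\cdot u-\zeta\cdot\nabla u-\nu\Delta\zeta&=-\vr w^0-z^0u .
\end{split}
\end{equation}
The divergence of $u\cdot\nabla\zeta+\zeta\,\nabla\cdot u-\zeta\cdot\nabla u$ equals that of $u\,\nabla\cdot\zeta$. Taking the gradient of the first equation and the divergence of the second, we conclude by uniqueness that
\[
W=W^0+(\nabla\cdot\zeta,\nabla\varphi).
\]
As $\nu T\le1$, \eqref{goal} will follow from $\|Y\|_{\cX_0}\le C\|W^0\|_{L^\infty L^2}$.

Put $\mathsf e=\frac12(\rho\varphi^2+k|\zeta|^2)$ and $J=\mathsf e\,u+\rho k\varphi\zeta$. Apart from viscous and source terms, \eqref{anti} gives $\partial_t\mathsf e+\nabla\cdot J=\mathcal K$, where
\[
\mathcal K=\tfrac12\varphi^2\big(\partial_t\rho+\nabla\cdot(\rho u)\big)+\tfrac12|\zeta|^2\big(\partial_tk+\nabla\cdot(ku)\big)+\varphi\,\zeta\cdot\nabla(\rho k)-k|\zeta|^2\nabla\cdot u+k\,\zeta\cdot(\zeta\cdot\nabla u).
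\]
By Proposition \ref{p:Visc}\textbf{(b)}, \textbf{(c)} and $h''(1)=2a-3$,
\[
\mathcal K=p\Big[(1-a)|\zeta|^2+(2a-2)\varphi\,\zeta\cdot\theta+(\zeta\cdot\theta)^2\Big]+O(\nu^{-m\gamma}t^{-2})|Y|^2 .
\]
On an outgoing wave, that is when $\zeta=\varphi\theta$, the bracket equals $a\varphi^2$. Only the upper bound for $ap$ is needed there. With $Y^\flat=\zeta-\varphi\theta$, we get
\[
\mathcal K\le\Big(\frac{C\e_*}t+\frac{C\nu^{-m\gamma}}{t^2}\Big)|Y|^2+C|p||Y||Y^\flat| .
\]

To control $Y^\flat$ we use the weight $g=2+\arctan q$. It satisfies
\[
\mathsf e\,\partial_tg+J\cdot\nabla g=\jq^{-2}(J\cdot\theta-\mathsf e)\le-\tfrac12\jq^{-2}|Y^\flat|^2+\frac{C\e_*}t|Y|^2 .
\]
Moreover $Cg|p||Y||Y^\flat|\le\frac12\jq^{-2}|Y^\flat|^2+C\jq^2p^2|Y|^2$, and $\jq^2p^2\la t^{-2}$. The functions $g\rho$ and $gk$ are uniformly Lipschitz, so the viscous terms contribute at most $-c\nu\|\nabla Y\|^2+C\nu\|Y\|^2$. Altogether,
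\[
\frac d{dt}\int g\,\mathsf e\,dx+c\nu\|\nabla Y\|^2\le C\Big(\frac{\e_*}t+\nu+\frac{\nu^{-m\gamma}}{t^2}\Big)\|Y\|^2+\frac{C\e_*}t\|W^0\|\|Y\| .
\]
Each coefficient on the right has bounded integral over $[t_1,1/\nu]$, and $g\mathsf e\sim|Y|^2$. Gronwall's inequality completes the proof.
\end{proof}

\subsection{Global existence}

For the solution of \eqref{NS}, let $W=\tilde U-U^*$. This pair is irrotational, and
\begin{equation}\label{decomp}
U=U^*+W+(0,\,v-\nu\nabla\ell).
\end{equation}

\begin{Theorem}\label{t:Existence}
There is $\delta_1>0$ such that, if $\delta$ and $\nu$ are small, the solution is global and for every $T\geq t_1$,
\begin{align}
\|W\|_{\cX_0}+\|W\|_{L^2L^\infty}&\le\nu^{3/4},\label{B1}\\
\|v\|_{\cX_1}+\|\jq^{-1}\nabla v\|_{L^2L^2}&\le\delta_1\nu,\label{B2}\\
\|\nabla^sU\|_{L^\infty L^2}+\nu^{1/2}\|\nabla^sU\|_{L^2L^2}&\le\nu^{-4}.\label{B3}
\end{align}
\end{Theorem}

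\begin{proof}
By Corollary \ref{c:Early} and Proposition \ref{p:Visc}\textbf{(d)},
\begin{equation}\label{init}
\|W(t_1)\|\la\nu,\qquad \|v(t_1)\|_{H^1}\le C(\e+\delta)\nu,\qquad \|U(t_1)\|_{H^s}\le1 .
\end{equation}
We assume \eqref{B1}--\eqref{B3} on $[t_1,T]$, and prove each with half the constant. The theorem then follows by continuity and the local theory.

We first record some consequences of the assumptions. Interpolating between \eqref{B1} and \eqref{B3} for the density shows that $\vr$ is uniformly small. The physical energy identity then gives
\begin{equation}\label{energy}
\|U\|_{L^\infty L^2}+\nu^{1/2}\|\nabla u\|_{L^2L^2}\le1 .
\end{equation}
Also $\nu^{1/2}\|\nabla\vr\|_{L^2L^2}\la1$ by \eqref{B1}. Hence $\|W\|_{\cX_{s-2}}+\|v\|_{\cX_{s-2}}\le C\nu^{-4}$. We interpolate this with \eqref{B1} and \eqref{B2}, using Gagliardo-Nirenberg in space and H\"older in time. Since $s=1000$, each derivative costs at most $\nu^{-0.006}$, and so
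\begin{equation}\label{interp}
\|W\|_{\cX_6}+\|W\|_{L^2W^{6,\infty}}\le\nu^{2/3},\qquad \|v\|_{\cX_6}\le\nu^{11/12}.
\end{equation}
Write $[f]=\|f\|_{L^2W^{2,\infty}}$. From \eqref{decomp}, \eqref{interp}, Proposition \ref{p:Visc}\textbf{(b)} and Sobolev's inequality,
\begin{equation}\label{table}
[U^*]+[\tilde U]+[\nabla\ell]\la\nu^{1/2},\qquad [v]+[u]\le C\nu^{5/12},\qquad \|U\|_{\cX_4}+\|\ell\|_{\cX_5}\la1,\qquad \|U\|_{L^\infty W^{2,\infty}}\le\nu^{1/2}.
\end{equation}

\medskip\noindent\textit{Claim One: the irrotational part satisfies \eqref{B1} with half the constant.}
We have $\mathcal LW=F$, where $F$ is the right side of \eqref{weq}, minus $\cN_\nu(U^*)$, minus the divergence of a term quadratic in $W$. We estimate $F$ using
\[
\|\nabla\cdot(fg)\|_{\cF_2}+\|f\nabla g\|_{\cF_2}\le C\nu^{-1/2}[f]\,\|g\|_{\cX_2}.
\]
The quadratic term in $W$ is at most $C\nu^{-1/2+4/3}=C\nu^{5/6}$. The terms $\nabla\cdot(\vr v)$, $\nabla(w\cdot v+\frac12|v|^2)$ and $\omega\times u$ are at most $C\nu^{-1/2+5/12+11/12}=C\nu^{5/6}$. Next,
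\[
\nu\|(\rho^{-1}-1)\cA u\|_{\cF_2}\le C\nu^{1/2}[\vr]\,\|\nabla u\|_{\cX_2}\la\nu .
\]
The terms carrying $\nu^2$ are at most $C\nu^{3/2}\|\nabla\ell\|_{L^2H^3}\la\nu$. Finally $\|\cN_\nu(U^*)\|_{\cF_2}\la\nu$. Thus $\|F\|_{\cF_2}\le C\nu^{5/6}$.

Proposition \ref{p:Stab} and \eqref{init} now give $\|W\|_{\cX_0}\la\nu^{5/6}$. Interpolating again, $\|W\|_{\cX_2}\le\nu^{4/5}$. We apply Proposition \ref{p:HeatWave} to
\[
(\partial_t+\cD)W=F+\nu\Delta W-\nabla\cdot(\mathsf f'(U^*)W).
\]
The $\cF_2$ norm of the right side is at most $C\nu^{5/6}+C(1+\nu^{-1/2}[U^*])\|W\|_{\cX_2}\la\nu^{4/5}$. Hence $\|W\|_{L^2L^\infty}\la\nu^{4/5}$, and the claim follows.

\medskip\noindent\textit{Claim Two: the incompressible part satisfies \eqref{B2} with half the constant.}
Here we cannot afford to lose any power of $\nu$. Let $\|f\|_*=\|f\|_{L^1L^2}+\nu^{-1/2}\|f\|_{L^2L^2}$. We apply Proposition \ref{p:Heat} to $v$ and to $\nabla v$ in \eqref{veq}. It bounds the left side of \eqref{B2} by $C(\|v(t_1)\|_{H^1}+\|\PP G\|_*)$. Note that
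\begin{equation}\label{prod}
\|f\nabla g\|_*\le C\nu^{-1/2}\|f\|_{L^2L^\infty}\|g\|_{\cX_1}.
\end{equation}

Split $u=v+(u-u^*-v)+u^*$ in the term $\omega\times u$. By \eqref{B2} we have $\|v\|_{L^2L^\infty}\le C\delta_1\nu^{1/2}$, so $\|\omega\times v\|_*\le C\delta_1^2\nu$. The middle piece is $O(\nu^{2/3})$ in $L^2L^\infty$, so it contributes $O(\nu^{7/6})$. For the last piece we use the weight:
\[
\|\omega\times u^*\|_*\le\|\jq^{-1}\omega\|_{L^2L^2}\big(\|\jq u^*\|_{L^2L^\infty}+\nu^{-1/2}\|\jq u^*\|_{L^\infty L^\infty}\big)\la\nu^{3/2}.
\]

In the viscous part of $G$, write
\[
(\rho^{-1}-1)\cA u=(1/\rho^*-1)\cA u^*+(1/\rho-1/\rho^*)\cA u+(1/\rho^*-1)\cA(u-u^*).
\]
After multiplication by $\nu$ and projection, the first term contributes $\la\nu^{3/2}$, by Proposition \ref{p:Visc}\textbf{(e)}. By \eqref{interp}, \eqref{table} and \eqref{prod}, the other two contribute $\la\nu^{7/6}$.

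The left side of \eqref{B2} is therefore at most $C(\e+\delta+\delta_1^2)\nu+\nu^{9/8}$. We choose $\delta_1$ small, then $\delta$, then $\nu$.

\medskip\noindent\textit{Claim Three: \eqref{B3} holds with half the constant.}
Put
\[
E=\sum_{|\alpha|=s}\int h'(\rho)|\partial^\alpha\vr|^2+\rho|\partial^\alpha u|^2\,dx,\qquad
I=\sum_{|\beta|=s-1}\int\partial^\beta u\cdot\nabla\partial^\beta\vr\,dx .
\]
We use the Moser inequality
\[
\|[\partial^\alpha,f]g\|\le C\big(\|\nabla f\|_{L^\infty}\|\nabla^{s-1}g\|+\|g\|_{L^\infty}\|\nabla^sf\|\big),
\]
the corresponding product estimate, and the smallness of $\|U\|_{W^{2,\infty}}$. With these, \eqref{NS} gives
\begin{align*}
\frac{dE}{dt}+c\nu\|\nabla^{s+1}u\|^2&\le C\big(\nu+\|\nabla U\|_{L^\infty}\big)\|\nabla^sU\|^2,\\
\frac{dI}{dt}+c\|\nabla^s\vr\|^2&\le C\|\nabla^su\|^2+C\nu^2\|\nabla^{s+1}u\|^2 .
\end{align*}
These are the estimates of \cite{MN}. We combine them with a large coefficient, $M=\nu^{-7.8/s}$. By \eqref{energy}, the quantity $\mathcal E=1+E+M\nu I$ is comparable to $1+\|\nabla^sU\|^2$.

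By \eqref{B2} and \eqref{B3},
\[
\|\nabla v\|_{L^\infty}\le C\|\nabla v\|^{1-\frac{3}{2(s-1)}}\|\nabla^sv\|^{\frac3{2(s-1)}}\le C\nu^{1-7.5/(s-1)}=o(M\nu).
\]
Also $\|\nabla U^*\|_{L^\infty}+\nu\|\nabla^2\ell\|_{L^\infty}\la\nu$, which is $o(M\nu)$ by the choice of $\gamma$. So \eqref{decomp} yields
\[
\|\nabla U\|_{L^\infty}\le o(M\nu)+\nu^{-1}\|\nabla W\|_{L^\infty}^2 .
\]
Plancherel's theorem gives $M\|\nabla^su\|^2\le\kappa\|\nabla^{s+1}u\|^2+C_\kappa M^s\|\nabla u\|^2$ for any $\kappa>0$. Taking $\kappa$ small, we arrive at
\[
\frac{d\mathcal E}{dt}+cM\nu\|\nabla^sU\|^2\le CM^s\nu\|\nabla u\|^2+C\nu^{-1}\|\nabla W\|_{L^\infty}^2\,\mathcal E .
\]
By \eqref{interp}, the integral of $\nu^{-1}\|\nabla W\|_{L^\infty}^2$ is at most $\nu^{1/3}$. Gronwall's inequality and \eqref{energy} then bound the left side of \eqref{B3} by $CM^{s/2}=C\nu^{-3.9}$.
\end{proof}

\section{Asymptotic approximation by Burgers' equation}

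It remains to prove \eqref{limit}. Let $\nu\to0$ with $\e\log(1/\nu)\to L>0$, and let $t=e^{\tau/\e}$. Every positive power of $\nu$ is then $o(\e)$. By passing to subsequences, we may assume that either $t\le t_1$ throughout or $t>t_1$ throughout.

Suppose $t\le t_1$, which forces $\tau<L$. Proposition \ref{p:Early} and Corollary \ref{c:Early} give $\|U-U^\circ\|=o(\e)$. Moreover $U^\circ=\e r^{-1}\cV(\tau)(1,\theta)+O(\e/t)$ in $L^2$. This proves \eqref{limit} in the first case.

Suppose $t>t_1$. By Theorem \ref{t:Existence} and Proposition \ref{p:Visc}\textbf{(b)},
\begin{equation}\label{UV}
\big\|U(t)-r^{-1}\chi(q/t)V(t)(1,\theta)\big\|\le\nu^{1/2}.
\end{equation}
The norm $\|V\|_{L^2_q}$ is nonincreasing in $t$. So Proposition \ref{p:Visc}\textbf{(a)} gives $\|V(t)\|^2_{L^2_q}\le C\e^2/(\nu(t-t_1))$. If $\tau>L$, then $\nu t\to\infty$, and the second line of \eqref{limit} follows.

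For $\tau<L$, fix $\sigma_0<\gamma L$. For $0\le\sigma\le\sigma_0$ put $V^\nu(\sigma)=\e^{-1}V(t_1e^{\sigma/\e})$. Then
\[
\partial_\sigma V^\nu+aV^\nu\partial_qV^\nu=\e^{-1}\nu^\gamma e^{\sigma/\e}\,\partial_q^2V^\nu,\qquad |V^\nu|\le C,\qquad a\,\partial_qV^\nu\le C,
\]
and the viscosity coefficient tends to zero uniformly in $\sigma$. By Proposition \ref{p:Early} and Sobolev's inequality on the sphere, $V^\nu(0)\to\cV((1-\gamma)L)$ in $L^2_q$ for each $\theta$.

Fix $\theta$. The two pointwise bounds give a local bound on the variation in $q$. Together with the equation, this makes $V^\nu$ precompact in $C([0,\sigma_0];L^2_{\rm loc})$. Every limit is a bounded weak solution of Burgers' equation satisfying Oleinik's one-sided condition. Such a solution is uniquely determined by its initial value \cite{Daf}, so the limit is $\cV((1-\gamma)L+\sigma)$.

No mass escapes to infinity. Indeed, for $K\ge1$ the equation gives
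\[
\frac d{d\sigma}\int\big(1-\chi(q/K)\big)(V^\nu)^2\,dq\le\frac CK .
\]
The convergence therefore holds in $C([0,\sigma_0];L^2_q)$. Dominated convergence in $\theta$ upgrades it to $L^2(dq\,d\theta)$. We now take $\sigma=\tau-\e\log t_1\to\tau-(1-\gamma)L$, with $\sigma_0$ chosen larger than this limit. Then \eqref{UV} gives the first line of \eqref{limit}. Theorem \ref{t:Summary} is proved. \qed

\appendix

\section{Proof of the linear estimates}\label{app:Lin}

\begin{proof}[Proof of Proposition \ref{p:Weight}]
Since $w$ is a gradient, $x_j\partial_jw_i=x_i\nabla\cdot w+(x_j\partial_i-x_i\partial_j)w_j$. Substitute $t\partial_t=S-x\cdot\nabla$ in the definition of $tF$. This gives
\[
|t\,\nabla\cdot w-r\partial_rz|+|t\nabla z-x\,\nabla\cdot w|\le C\big(|\Gamma^{\le1}Z|+t|F|\big).
\]
Add and subtract the first expression and the radial part of the second. This bounds $(t+r)(\nabla\cdot w-\partial_rz)$ and $(t-r)(\nabla\cdot w+\partial_rz)$ by the same right side. The tangential part of $\nabla z$ is controlled with weight $t$ by the second expression, and with weight $r$ by $\Omega z$. Hence $\jq(|\nabla z|+|\nabla\cdot w|)$ obeys the same bound. The div-curl identity for $\jq w$ gives $\|\jq\nabla w\|\le C(\|\jq\nabla\cdot w\|+\|w\|)$, and \textbf{(a)} follows.

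For \textbf{(b)} we may assume $t\ge2$. Where $r\ge t/4$, Sobolev's inequality on the sphere and integration in $r$ give
\[
r^2|Z|^2\le C\|\Omega^{\le2}Z\|\,\|\nabla\Omega^{\le2}Z\| .
\]
Where $r\le t/4$, apply $\|f\|_{L^\infty}\le C\|\nabla f\|_{H^1}$ to $f=\chi(r/t)Z$. On the support of $f$ we have $\jq\ge t/2$, so \textbf{(a)}, used for $Z$ and $\nabla Z$, gives the result.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:Heat}]
Multiply the equation by $gz$, where $g=2+\arctan q$, and integrate. With $F=F_1+\nu^{1/2}\nabla\cdot F_2$,
\[
\frac12\frac d{dt}\int g|z|^2+\frac12\|\jq^{-1}z\|^2+\mu\nu\int g|\nabla z|^2\le C\nu\|\jq^{-1}z\|\|\nabla z\|+C\|F_1\|\|z\|+C\nu^{1/2}\|F_2\|\big(\|\nabla z\|+\|\jq^{-1}z\|\big).
\]
For small $\nu$ the first term on the right is absorbed on the left. Integration in time finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:HeatWave}]
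On irrotational pairs, $e^{-t\cD}$ is a combination of the half-wave groups $e^{\pm it|\xi|}$. At dyadic frequency $\lambda$ its kernel is $O(\lambda^3(1+\lambda|t|)^{-1})$. The $TT^*$ argument and Young's inequality give, on any time interval $I$,
\[
\|e^{-t\cD}f_\lambda\|_{L^2(I)L^\infty}\le C\lambda\log^{1/2}(2+\lambda|I|)\,\|f_\lambda\| .
\]
Write $F=F_1+\nu^{1/2}\nabla\cdot F_2$. After projecting, we may assume that both pieces are irrotational. Cut $[t_1,T]$ into intervals $I$ of length $(\nu\lambda^2)^{-1}$, the last one possibly shorter. On each of them, Duhamel's formula gives
\[
\|Z_\lambda\|_{L^2(I)L^\infty}\le C\lambda\log^{1/2}\Big(2+\frac1{\nu\lambda}\Big)\Big(\inf_I\|Z_\lambda\|+\|F_{1,\lambda}\|_{L^1(I)L^2}+\|F_{2,\lambda}\|_{L^2(I)L^2}\Big).
\]
On intervals of full length, $\inf_I\|Z_\lambda\|^2\le C\nu\|\nabla Z_\lambda\|_{L^2(I)L^2}^2$. On the last interval we use $\|Z_\lambda\|_{L^\infty L^2}$ instead. Now sum the squares over $I$, and then sum over $\lambda$, using
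\[
\sum_\lambda\lambda(1+\lambda)^{-2}\log^{1/2}\big(2+1/(\nu\lambda)\big)\le C|\log\nu|^{1/2}.\qedhere
\]
\end{proof}

\section{Proof of Proposition \ref{p:Profile}}\label{app:Prof}

Put $\phi=\Psi/r$, $\mathsf v=\Psi_q$ and $\vr=\mathsf v/r+b\mathsf v^2/r^2$. Write $\equiv$ for equality modulo terms $\mathcal B/r^3$. At fixed $x$ we have $\partial_t\Psi=\Psi_t-\mathsf v$. Also $\Delta\phi=\mathsf v_q/r+\Delta_\theta\Psi/r^3$, and $\frac1t-\frac1r=\frac q{tr}$.

The velocity component of $\cN_\sigma(U[\Psi])$ is the gradient of
\[
\partial_t\phi-\sigma\Delta\phi+h(1+\vr)+\tfrac12|\nabla\phi|^2\equiv\frac er-\frac{a\mathsf v^2}{2tr}+\Big(b+\frac{1+h''(1)}2\Big)\frac{\mathsf v^2}{r^2}\equiv\frac er,
\]
because $b+\frac12(1+h''(1))=\frac a2$. For the density component we use $\mathsf v_t-\sigma\mathsf v_{qq}=e_q-\frac at\mathsf v\mathsf v_q$. This gives
\begin{align*}
(\partial_t-\sigma\Delta)\frac{\mathsf v}r+\Delta\phi&\equiv\frac{e_q}r-\frac{a\mathsf v\mathsf v_q}{r^2},\\
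(\partial_t-\sigma\Delta)\frac{b\mathsf v^2}{r^2}&\equiv\frac{2b\,(\mathsf ve_q-\sigma\mathsf v_q^2-\mathsf v\mathsf v_q)}{r^2},\\
\nabla\cdot(\vr\nabla\phi)&\equiv\frac{2\mathsf v\mathsf v_q}{r^2}.
\end{align*}
In the sum, the terms $\mathsf v\mathsf v_q/r^2$ cancel, since $a+2b=2$. \qed

\section{Proof of Proposition \ref{p:Visc}}\label{app:Visc}

\subsection{Estimates for the viscous Burgers equation}

By Proposition \ref{p:Early}\textbf{(b)} and Sobolev's inequality on the sphere,
\[
\sup_\theta\big(\|\Omega^k\Phi(t_1)\|_{H^j_q}+\|\Omega^k(qV)(t_1)\|_{H_q^j}\big)\le C\e\qquad\text{for }j+k\le s+12 .
\]
The solution of \eqref{HJ} is global, smooth in all variables, and rapidly decreasing in $q$. The maximum principle gives $|V|\le C\e$. The function $y=aV_q$ satisfies $y_t+\frac atVy_q+\frac1ty^2=\nu y_{qq}$, so also $aV_q\le C\e$.

In this subsection all spatial norms are taken in $q$, and we put
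\[
|\Theta|_j=\sup_\theta\big(\|\Theta\|_{L^\infty H^j}+\nu^{1/2}\|\Theta_q\|_{L^2H^j}\big).
\]
For $a'\in\{a,a/2\}$ consider the linear equation
\begin{equation}\label{lin1}
\Theta_t+\frac{a'}tV\Theta_q-\nu\Theta_{qq}=f_1+\nu^{1/2}\partial_qf_2 .
\end{equation}
In the $L^2$ energy identity, the transport term produces $\frac{a'}t\int V_q\Theta^2$. For $t\le1/\nu$ this is at most $\frac{C\e}t\|\Theta\|^2$. For $t\ge1/\nu$ we integrate by parts and bound it by $\frac\nu2\|\Theta_q\|^2+\frac C{\nu t^2}\|\Theta\|^2$. Both coefficients have bounded integrals over their respective ranges. Hence
\begin{equation}\label{lin2}
|\Theta|_j\la\sup_\theta\big(\|\Theta(t_1)\|_{H^j}+\|f_1\|_{L^1H^j}+\|f_2\|_{L^2H^j}\big)
\end{equation}
holds for $j=0$, and in that case with no loss of a power of $\nu$. Taking $\Theta=\Phi$ gives $|\Phi|_0\le C\e$. As $\|V\|_{L^2}$ is nonincreasing, this proves \textbf{(a)}.

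For $j\ge1$, Moser's inequality gives
\[
\frac d{dt}\|\partial_q^j\Phi\|^2+\nu\|\partial_q^{j+1}\Phi\|^2\le\frac C{\nu t^2}\|\partial_q^{j-1}(V^2)\|^2\le C\nu^{-2\gamma}\,\nu\|\partial_q^j\Phi\|^2 .
\]
By induction, $|\Phi|_j\la1$ for $j\le s+12$. The same induction, with $V\Theta_q$ in place of $V^2$, extends \eqref{lin2} to $j\le s+11$.

For $k\ge1$, the function $\Omega^k\Phi$ solves \eqref{lin1} with $a'=a$. Its source is a sum of terms $t^{-1}\Omega^{k'}V\,\partial_q\Omega^{k''}\Phi$ with $k',k''<k$. For $j\ge1$, such a term is bounded in $L^1H^j$ by
\[
C(\nu t_1)^{-1/2}\,|\Omega^{k'}\Phi|_{j+1}\,|\Omega^{k''}\Phi|_j .
\]
Induction on $k$ gives $|\Omega^k\Phi|_j\la1$ for $j\ge1$ and $j+k\le s+12$. Finally, $qV$ solves \eqref{lin1} with $a'=a$, $f_1=\frac atV^2$ and $f_2=-2\nu^{1/2}V$. Repeating the induction, we obtain
\begin{equation}\label{adm}
|\Omega^k\Phi|_j+|\Omega^k(qV)|_j\la1\qquad\text{for }j+k\le s+10 .
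\end{equation}

\subsection{Estimates for $U^*$}

Let $B$ denote any function supported in $|q|\le t/2$ with $\sup_{t,\theta}\|\Omega^kB\|_{H^j_q}\la1$ for the orders that we need, which never exceed $s+5$. By \eqref{adm}, $\Psi$, $q\Psi_q$ and their derivatives in $q$ and $\theta$ are of this type, and so are their products. The function $B/r^n$ is $\la t^{-n}$ pointwise, and $\la t^{1-n}$ in $L^2(\R^3)$. With $\chi=\chi(q/t)$ we have
\[
\Psi_q=\chi V+B/t,\qquad U^*=\chi V(1,\theta)/r+B/r^2 .
\]
Since $\nu^{-m\gamma}/t\le\e_*$, part \textbf{(b)} follows from \textbf{(a)} and \eqref{adm}.

Where $\chi\ne1$ we have $|q|\ge t/4$, so that $V=(qV)/q$ gains a factor $1/t$. The error in Proposition \ref{p:Profile}, with $\sigma=\nu$, is therefore
\[
e=-\frac q{t^2}\chi'\Phi+\frac B{t^2},\qquad\text{whence}\qquad e=\frac Bt,\quad e_q=\frac B{t^2}.
\]
In particular $\Psi_{qt}=B/t$ for $t\le1/\nu$. We also have $\Psi_{qq}=\chi V_q+B/t$. Differentiating the formula for $U[\Psi]$ now gives \textbf{(c)}.

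Proposition \ref{p:Profile} yields
\[
\cN_\nu(U^*)=\big(-2b\nu\Psi_{qq}^2/r^2,\ 0\big)+B/r^3 .
\]
The second term is $\la1/t_1$ in $L^1H^2$. The first is $\la\nu\,t_1^{-1/2}\sup_\theta\|\Psi_{qq}\|_{L^2_tH^2_q}\la\nu$. At $t=t_1$ we have $\Psi=\chi^2r\bar\phi$. Hence
\[
u^*=\nabla(\chi^2\bar\phi),\qquad \vr^*=\chi^2\partial_r\bar\phi+O(|\bar\phi|/t_1)+B/r^2 .
\]
Since $|1-\chi^2|\le4|q|/t_1$, Proposition \ref{p:Early}\textbf{(b)} gives $\|U^*(t_1)-\bar U(t_1)\|\la1/t_1$. This proves \textbf{(d)}.

For \textbf{(e)}, note that
\[
(1/\rho^*-1)\cA u^*=-2\theta\,\Psi_q\Psi_{qqq}/r^2+B/r^3 .
\]
Let $\Pi=2\int_r^\infty\Psi_q\Psi_{qqq}\,r^{-2}dr$, the integral being taken along rays. Then $\Pi\in H^1(\R^3)$, it vanishes for $r\ge3t/2$, and $|\nabla_\theta\Pi|\la t^{-2}$ by the Cauchy-Schwarz inequality. The leading term above equals $\nabla\Pi-r^{-1}\nabla_\theta\Pi$. The projection $\PP$ annihilates $\nabla\Pi$, while $\|r^{-1}\nabla_\theta\Pi\|\la t^{-3/2}$. \qed

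\end{document}
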